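\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

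\title[Koll\'ar's conjecture and big nodes]
{Koll\'ar's conjecture for rational surface singularities with big nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14B07, 14J17, 14E30}
\keywords{canonical algebra, $P$-modification, rational surface singularity}

\begin{abstract}
We prove Koll\'ar's conjecture on the finite generation of canonical algebras of smoothings for every rational surface singularity whose nodes $E$ satisfy $-E^2\ge \val(E)+3$. The number of nodes, the other exceptional curves and the analytic structure are arbitrary. The proof combines the semistable minimal model program with a description of pluricanonical forms near a node. In addition:

-- The resulting $P$-modifications are semi-log canonical, and their total spaces have canonical singularities.

-- The constant $3$ is optimal. For every $r\ge 9$, the conjecture fails for a weighted homogeneous singularity with $r$ arms and a central curve of self-intersection $-(r+2)$.
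\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove that every smoothing of a rational surface singularity comes from a $\QQ$-Gorenstein smoothing of a partial modification, provided that each node of the resolution graph has weight at least its valency plus three. To do so, we show that the stable model of the smoothing has no exceptional divisor; see Section~\ref{section:small}. In the other direction, we use smoothings of negative weight to show that three cannot be replaced by two; see Section~\ref{section:sharp}. We work with complex analytic germs throughout.

\subsection{Canonical algebras and $P$-modifications}

Let $(X,0)$ be a rational surface singularity. By a \emph{smoothing} we mean a flat map germ $t\colon(\cX,0)\to(\CC,0)$ with central fiber $X$ and with smooth nearby fibers. Its \emph{canonical algebra} is
\[
\cR(\cX)=\bigoplus_{k\ge0}\cO_{\cX}(kK_{\cX}).
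\]

\begin{conjecture}[{Koll\'ar~\cite[6.2.1]{Kollar}}]
The algebra $\cR(\cX)$ is finitely generated over $\cO_{\cX}$.
\end{conjecture}

When this holds, $\cU=\Proj\cR(\cX)$ is a small modification of $\cX$ with relatively ample canonical divisor. Its central fiber $U\to X$ is a \emph{$P$-modification}, and the given smoothing is the blow-down of the $\QQ$-Gorenstein smoothing $\cU$ of $U$.

The model for the conjecture is the theorem of Koll\'ar--Shepherd-Barron~\cite{KSB} on quotient singularities. There $U$ is a \emph{$P$-resolution}, that is, it is normal with only singularities of class $T$. Stevens~\cite{Stevens} describes the $P$-modifications of rational quadruple points, and H.~Park--Shin~\cite{Park-Shin} treat various sandwiched singularities, among them Wahl's singularities $W(p,q,r)$. The result closest to ours is due to Jeon--Shin~\cite{Jeon-Shin}. They consider a weighted homogeneous singularity with $r$ arms whose central curve has self-intersection at most $-(r+3)$, and they prove that every component of its deformation space comes from a $P$-resolution. Their proof lists the incidence matrices of the singularity and realizes each one by a $P$-resolution. It uses the fact that such a matrix determines a component, which is proved in \cite{Park-Shin} for these weighted homogeneous singularities.

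General rational singularities behave much worse. The recent preprint \cite{Smoothing} studies a family of smoothings in which finite generation is tied to a parameter being a root of unity. It also shows that $\Proj\cR(\cX)$ may have non-rational singularities along a curve and fail to be Gorenstein there, which answers two questions of Koll\'ar~\cite[6.2.2]{Kollar}. So one asks which conditions on the resolution graph guarantee the conjecture, and in particular whether the inequality of Jeon--Shin suffices for graphs of arbitrary shape.

\subsection{Singularities with big nodes}

Let $E_v$ be the exceptional curves of the minimal resolution of $X$, and let $\val(v)$ be the valency of $v$ in the dual graph. We call
\[
e(v)=-E_v^2-\val(v)
\]
the \emph{excess} of $v$. A \emph{node} is a vertex with $\val(v)\ge3$, and we say that it is \emph{big} if $e(v)\ge3$.

\begin{maintheorem}[Theorem~\ref{theorem:main}]
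Suppose that all nodes of $X$ are big. Then $\cR(\cX)$ is finitely generated for every smoothing $\cX$ of $X$. The threefold $\Proj\cR(\cX)$ has canonical singularities, and its central fiber is an irreducible semi-log canonical surface.
\end{maintheorem}

Canonical singularities are rational and are Gorenstein in codimension two. Hence neither pathology of $\Proj\cR(\cX)$ found in \cite{Smoothing} occurs in this class. We do not assert that $U$ is a $P$-resolution, so in the weighted homogeneous case the conclusion of \cite{Jeon-Shin} is more precise than ours.

We outline the proof, which does not use the list of deformation components. As in \cite{KSB}, we make a base change and take the canonical model $\cY\to\cX$ of a semistable resolution. The task is to exclude exceptional divisors. If there is one, we find one that is attached to the strict transform of $X$ along a node, in such a way that a hyperplane section is a local coordinate there (Lemma~\ref{lemma:good-curve}). A big node meets three branches of the hyperplane section. In the equations of de Jong--van Straten~\cite{dJvS}, these branches define a function $z$ on $\cX$. The main point is that the residue of a pluricanonical form has at most two poles on a general curve $z=\mathrm{const}$ (Proposition~\ref{proposition:key}). This contradicts the ampleness of $K_{\cY}$.

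\subsection{Sharpness of the bound}

\begin{maintheorem}[Theorem~\ref{theorem:sharp}]
For every $r\ge9$ there is a weighted homogeneous rational surface singularity, with $r$ arms and with central curve of self-intersection $-(r+2)$, which has a smoothing whose canonical algebra is not finitely generated.
\end{maintheorem}

Thus, for an integer $e$, Koll\'ar's conjecture holds for all rational surface singularities whose nodes have excess at least $e$ if and only if $e\ge3$.

The smoothings are cones over rational surfaces, following Pinkham~\cite{Pinkham-1978}. The obstruction is a line bundle of infinite order on a contractible curve, an idea that goes back to Zariski~\cite{Zariski}; compare the root of unity condition in \cite{Smoothing}. We claim no priority for the failure of the conjecture as such. The point of Main Theorem~2 is that it fails at excess two, immediately below the range of Main Theorem~1.

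\subsection*{Organization}

Section~\ref{section:generalities} sets up equations for singularities with reduced fundamental cycle. In Section~\ref{section:stable} we study the double curves of stable models, and in Section~\ref{section:forms} we describe pluricanonical forms at a big node. The two are combined in Section~\ref{section:small} to prove Main Theorem~1. Section~\ref{section:sharp} contains the examples and can be read on its own.

\section{Generalities on singularities with reduced fundamental cycle}
\label{section:generalities}

\subsection{Nodes and legs}

Let $\widetilde X\to X$ be the minimal resolution of a rational surface singularity. Its exceptional divisor is a tree of smooth rational curves with normal crossings. The fundamental cycle is reduced if and only if $e(v)\ge0$ for all $v$. This is automatic when all nodes are big, and we assume it in Sections~\ref{section:generalities}--\ref{section:small}.

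Fix a general element $f_0$ of the maximal ideal of $\cO_X$. By Artin~\cite{Artin}, its divisor on $\widetilde X$ is
\begin{equation}\label{equation:divisor}
\dv(f_0)=\sum_v E_v+\Gamma_1+\dots+\Gamma_m ,
\end{equation}
where the $\Gamma_i$ are disjoint smooth curve germs, each meeting the exceptional divisor transversally at a smooth point. Exactly $e(v)$ of them meet $E_v$. We call these the \emph{legs} at $v$.

\begin{example}\label{example:two-nodes}
A singularity with the following graph has two big nodes and ten legs, whatever the length of the middle chain. It is neither weighted homogeneous nor log canonical.
\[
\begin{tikzpicture}[font=\scriptsize]
\draw (-1,.5)--(0,0)--(-1,-.5) (0,0)--(1.4,0)
      (2.1,0)--(3.5,0) (4.5,.5)--(3.5,0)--(4.5,-.5);
\draw[dotted] (1.4,0)--(2.1,0);
\foreach \x/\y/\w in {-1/.5/3,-1/-.5/3,0/0/6,1/0/2,2.5/0/2,3.5/0/6,4.5/.5/3,4.5/-.5/3}
  \fill (\x,\y) circle (1.7pt) node[above] {$-\w$};
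\end{tikzpicture}
\]
\end{example}

\subsection{Equations of a smoothing}

\begin{proposition}[Rim; see de Jong--van Straten~\cite{dJvS}]
\label{proposition:equations}
The curve $\{f_0=0\}\subset X$ is isomorphic to the union of the coordinate axes in $\CC^m$. If $m\ge3$, then any deformation of this curve over a smooth germ $B$ is given in $\CC^m\times B$ by equations
\begin{equation}\label{equation:quadrics}
(x_i-a_{ij})(x_j-a_{ji})=\varphi_{ij}\qquad(i\ne j),
\end{equation}
where $a_{ij}$ and $\varphi_{ij}=\varphi_{ji}$ lie in the maximal ideal of $\cO_B$ and satisfy
\begin{equation}\label{equation:Rim}
\varphi_{ij}=(a_{ik}-a_{ij})(a_{jk}-a_{ji})\qquad\text{for all distinct $i,j,k$.}
\end{equation}
\end{proposition}

Assume $m\ge3$. Let $\cX$ be a smoothing of $X$, and let $f\in\cO_{\cX}$ be any lift of $f_0$. Since $t,f$ is a regular sequence, the map $(f,t)\colon\cX\to B=(\CC^2,0)$ is flat. So $\cX$ is given by \eqref{equation:quadrics} with $\cO_B=\CC\{f,t\}$. We number the coordinates so that $\Gamma_i$ maps onto the $x_i$-axis. Let $\overline{\cX}\subset\PP^m\times B$ be defined by the homogenizations of \eqref{equation:quadrics}.

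\begin{lemma}\label{lemma:compactification}
After shrinking $B$, the space $\overline{\cX}$ is smooth outside the origin.
\end{lemma}

\begin{proof}
The fiber over $0\in B$ consists of $m$ lines through the origin. Near a point of the $i$-th line other than the origin, the equations that involve $x_i$ read
\begin{equation}\label{equation:solve}
x_j=a_{ji}+\frac{\varphi_{ij}}{x_i-a_{ij}}\qquad(j\ne i).
\end{equation}
By \eqref{equation:Rim} they give $x_j-a_{jk}=(a_{ji}-a_{jk})(x_i-a_{ik})/(x_i-a_{ij})$, and this implies the remaining equations. Hence $x_i$ identifies $\overline{\cX}$ with $\PP^1\times B$ near such a point, including the point at infinity. A punctured neighborhood of the origin is smooth because $\cX$ is a smoothing. The lemma follows since $\overline{\cX}$ is proper over $B$.
\end{proof}

\begin{lemma}\label{lemma:orders}
Let $\Gamma_i$ and $\Gamma_j$ be two legs at the same vertex $v$.
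\begin{enumerate}
\item Near the point $\Gamma_i\cap E_v$ of $\widetilde X$, the divisor of $x_i-a_{ij}$ is $E_v$.
\item For $k\ne i,j$, the series $(a_{ik}-a_{ij})(f,0)$ has order one. In particular, $a_{ik}-a_{ij}$ is a prime element of $\cO_B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $x_i-a_{ij}$ restricts to a coordinate on $\Gamma_i$, and $x_j-a_{ji}$ restricts to a coordinate on $\Gamma_j$. So both are nonzero on $X$, and their product $\varphi_{ij}(f_0,0)$ is a unit times $f_0^c$ for some $c$. Their divisors are therefore supported on \eqref{equation:divisor}. Near $\Gamma_i\cap E_v$ the divisor of $x_i-a_{ij}$ is thus a multiple of $E_v$, and restriction to $\Gamma_i$ shows that the multiple is one. This proves (1).

By symmetry $x_j-a_{ji}$ also has order one along $E_v$, so $c=2$. Both factors in \eqref{equation:Rim} vanish at the origin, which proves (2).
\end{proof}

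\section{Stable models and their double curves}
\label{section:stable}

\subsection{Stable models}

\begin{definition}
A \emph{stable model} of a smoothing $\cX$ is a projective morphism $g\colon\cY\to\cX$ from a normal threefold such that
\begin{enumerate}
\item $g$ is an isomorphism over $\cX\setminus\{0\}$;
\item $Y_0=\dv(t)$ is reduced, and $(\cY,Y_0)$ is log canonical;
\item $K_{\cY}$ is $g$-ample.
\end{enumerate}
\end{definition}

By (1) and (2), a stable model has canonical singularities, since $t$ has order at least one along every divisor centered in $Y_0$. So $\cY$ is Cohen--Macaulay, and $Y_0$ is semi-log canonical by adjunction. By a \emph{base change} we mean the extraction of a root of $t$.

\begin{proposition}[{cf.~Koll\'ar--Shepherd-Barron~\cite{KSB}, Koll\'ar--Mori~\cite[Chapter~7]{KM}}]
\label{proposition:stable}
Every smoothing has a stable model after a base change. Any base change of a stable model is a stable model.
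\end{proposition}

\begin{proof}
By semistable reduction \cite{KKMS}, after a base change there is a projective resolution $\cV\to\cX$ whose central fiber $V_0$ is a reduced divisor with simple normal crossings. The canonical algebra of $\cV$ over $\cX$ is finitely generated; see Fujino~\cite{Fujino} for the analytic setting. Let $\cY$ be its $\Proj$. Then (1) holds because $\cX\setminus\{0\}$ is smooth. As $V_0$ is principal, $(\cY,Y_0)$ is the log canonical model of $(\cV,V_0)$, which gives (2) and (3).

A base change $\cY'\to\cY$ is normal, because $Y_0$ is reduced. Moreover $K_{\cY'}+Y_0'$ is the pull-back of $K_{\cY}+Y_0$, so (2) and (3) are preserved.
\end{proof}

Fix a stable model $\cY$. The components of $Y_0$ are the strict transform $Y$ of $X$ and the exceptional divisors of $g$, which are projective surfaces. Outside finitely many points, $Y_0$ is smooth or has two smooth transversal branches.

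\subsection{Double curves}

Call a node a \emph{fork} if it has valency three and two of its neighbors are $(-2)$-curves of valency one.

\begin{lemma}\label{lemma:node}
Let $\Delta\subset Y$ be a curve which lies on an exceptional divisor of $g$. Then $Y\dashrightarrow\widetilde X$ is an isomorphism at a general point of $\Delta$, and it maps $\Delta$ to $E_v$ for a node $v$ which is not a fork.
\end{lemma}

\begin{proof}
Let $V$ be a resolution of the normalization of $Y$, and let $\mu\colon V\to\widetilde X$ be the induced morphism. By adjunction, the pull-back of $K_{\cY}+Y_0$ to $V$ is $L=K_V+D$, where $D$ is exceptional over $X$ and has coefficients at most $1$. The divisor $L$ is nef over $X$. The strict transform $\Delta'$ of $\Delta$ has coefficient $1$ in $D$, and $L\cdot\Delta'>0$. Write
\[
\mu_*L=K_{\widetilde X}+\sum\beta_wE_w,\qquad L=\mu^*\mu_*L-P .
\]
Then $\beta_w\le1$, and $P$ is effective by the negativity lemma.

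Suppose that $\Delta'$ is $\mu$-exceptional. Then $P\cdot\Delta'<0$, so $\Delta'$ occurs in $P$, and its coefficient in $D+P$ exceeds $1$. This is impossible, since $D+P$ is the crepant pull-back of a normal crossing divisor with coefficients at most $1$.

So $\Delta'$ is the strict transform of some $E_v$ with $\beta_v=1$, and
\[
0<L\cdot\Delta'\le L\cdot\mu^*E_v=-2+\sum_{w\text{ adjacent to }v}\beta_w .
\]
Hence $v$ is a node. If a neighbor $w$ is a $(-2)$-curve of valency one, then $0\le L\cdot\mu^*E_w=1-2\beta_w$. So the sum above would be at most $2$ for a fork.
\end{proof}

\begin{lemma}\label{lemma:good-curve}
Suppose that $g$ has an exceptional divisor. Then there are a lift $f$ of $f_0$, an exceptional divisor $E$ and a curve $\Delta\subset E\cap Y$ such that, at a general point of $\Delta$,
\begin{equation}\label{equation:local}
\cY=\{f\eta=t^n\}\subset\CC^4_{f,\eta,\zeta,t},\qquad
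Y=\{\eta=t=0\},\qquad E=\{f=t=0\}
\end{equation}
for suitable local functions $\eta,\zeta$ and some $n\ge1$.
\end{lemma}

\begin{proof}
Take any lift $f$ and any exceptional divisor. At a general point of this divisor, choose coordinates $(y_1,y_2,t)$ on $\cY$ and write $f=\sum_{k\ge1}c_k(y)t^k$. As $df\wedge dt\ne0$, there is a first non-constant coefficient $c_{k_0}$. We replace $f$ by $f-\sum_{k<k_0}c_kt^k$.

Now there is an exceptional divisor $E$ on which $f/t^{h}$ is non-constant, where $h=\ord_Ef$. Choose such an $E$ with $h$ minimal. Since $E$ is projective, $(f/t^h)|_E$ has a pole along a curve in the normalization of $E$. The image $\Delta\subset E$ of that curve lies in the polar divisor of $f/t^h$ on $\cY$. So $\Delta$ lies on a component $E'$ of $Y_0$ with $h'=\ord_{E'}f<h$. Only $E$ and $E'$ pass through a general point of $\Delta$. Hence $f/t^{h'}$ is holomorphic there. It vanishes on $\Delta$ but not on $E'$, so it is non-constant on $E'$. By the minimality of $h$, we have $E'=Y$.

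At a general point of $\Delta$, the threefold $\cY$ is a smoothing of a normal crossing singularity. So it has an equation $\xi\eta=t^n$ in coordinates $(\xi,\eta,\zeta,t)$, with $Y=\{\eta=t=0\}$ and $E=\{\xi=t=0\}$. Substituting $\eta=t^n/\xi$, we can write every holomorphic germ uniquely as
\begin{equation}\label{equation:expansion}
\sum_{j\ge0,\ ni+j\ge0}c_{ij}(\zeta)\,\xi^it^j .
\end{equation}
Its order along $E$ is the least value of $ni+j$ that occurs.

Apply this to $f$. By Lemma~\ref{lemma:node} and \eqref{equation:divisor}, $f|_Y$ has a simple zero along $\Delta$. So the monomial $\xi$ occurs, and $h\le n$. On the other hand,
\[
(f/t^h)|_E=\sum_{ni+j=h}c_{ij}(\zeta)\eta^{-i}
\]
has a pole along $\Delta$. So some $i\ge1$ occurs in this sum, and $h\ge n$. Thus $h=n$. Since $\dv(\xi)=nE$, the quotient $f/\xi$ is holomorphic, and restriction to $Y$ shows that it is a unit at a general point of $\Delta$. We replace $(\xi,\eta)$ by $(f,\eta\xi/f)$.
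\end{proof}

\section{Pluricanonical forms at a big node}
\label{section:forms}

In this section we fix a stable model $\cY$, a lift $f$ of $f_0$, and a big node $v$. Let $\Gamma_1,\Gamma_2,\Gamma_3$ be legs at $v$.

\subsection{The function defined by three legs}

In the notation of \eqref{equation:quadrics}, put
\begin{gather*}
p_1=a_{13}-a_{12},\qquad p_2=a_{23}-a_{21},\qquad p_3=a_{32}-a_{31},\\
\psi_j=a_{1j}-a_{12}\quad(j\ge2),\qquad z=\frac{x_1-a_{12}}{p_1}.
\end{gather*}
Thus $\psi_2=0$, $\psi_3=p_1$, and $x_1-a_{1j}=p_1z-\psi_j$. By Lemma~\ref{lemma:orders}, each $p_i$ is prime and contains the monomial $f$. The same lemma shows that the divisor of $z$ on $\widetilde X$ is $-\Gamma_1$ near $\Gamma_1\cap E_v$. Hence
\begin{equation}\label{equation:nonconstant}
\text{$z$ restricts to a non-constant rational function on $E_v$.}
\end{equation}
We call an index $j\ge2$ \emph{ordinary} if $p_1$ divides $\psi_j$, and \emph{special} otherwise. The next lemma is the reason for requiring three legs.

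\begin{lemma}\label{lemma:special}
If $j$ is special, then $\psi_j=\gamma_jp_2$ for a unit $\gamma_j\in\cO_B$. The constant $\gamma=\gamma_j(0)$ is the same for all special $j$.
\end{lemma}

\begin{proof}
A special index satisfies $j\ge4$. By \eqref{equation:Rim},
\[
\psi_j(a_{2j}-a_{21})=\varphi_{12}=p_1p_2,\qquad
(\psi_j-p_1)(a_{3j}-a_{31})=\varphi_{13}=-p_1p_3 .
\]
All the factors are prime by Lemma~\ref{lemma:orders}. Since $p_1$ does not divide $\psi_j$, unique factorization shows that $\psi_j$ is a unit times $p_2$ and that $\psi_j-p_1$ is a unit times $p_3$. Moreover $p_3$ does not divide $p_2$. Otherwise it would divide $p_1$, and $p_1,p_2,p_3,\psi_j$ would all be associates.

If $j$ and $j'$ are special, then $p_3$ divides $\psi_j-\psi_{j'}=(\gamma_j-\gamma_{j'})p_2$. So it divides $\gamma_j-\gamma_{j'}$, which therefore vanishes at the origin.
\end{proof}

Set
\[
Q=\prod_{j\text{ ordinary}}(z-\psi_j/p_1)\prod_{j\text{ special}}(p_1z-\gamma_jp_2)\ \in\ \cO_B[z].
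\]

\begin{lemma}\label{lemma:forms}
For $k\ge1$, the $\cO_{\cX}$-module $g_*\cO_{\cY}(kK_{\cY})$ is generated by finitely many forms
\[
\sigma=\frac{P}{Q^N}\,(df\wedge dz\wedge dt)^{\otimes k},\qquad P\in\cO_B[z],\quad N\ge0 .
\]
\end{lemma}

\begin{proof}
The sheaf $g_*\cO_{\cY}(kK_{\cY})$ is the sheaf of $k$-canonical forms outside the origin. By Lemma~\ref{lemma:compactification} it extends, with this property, to a coherent sheaf on $\overline{\cX}$. After shrinking $B$, its twist by a large multiple of the hyperplane at infinity is generated by finitely many sections. So we may take generators $\sigma$ that are meromorphic on $\overline{\cX}$, and holomorphic away from the origin and the hyperplane at infinity.

By \eqref{equation:solve} with $i=1$, the map $(f,t,z)\colon\overline{\cX}\dashrightarrow B\times\PP^1$ is bimeromorphic. Its inverse is
\[
x_1=a_{12}+p_1z,\qquad x_j=a_{j1}+\frac{\varphi_{1j}}{p_1z-\psi_j}\quad(j\ge2).
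\]
Hence $\sigma=\rho\,(df\wedge dz\wedge dt)^{\otimes k}$, where $\rho$ is meromorphic on $B\times\PP^1$. Thus $\rho$ lies in the fraction field of $\cO_B[z]$.

Let $j$ be ordinary, and choose $l\in\{2,3\}$ with $l\ne j$. By \eqref{equation:Rim}, $\varphi_{1j}$ is divisible by $\psi_l-\psi_j$, and hence by $p_1$. So $p_1$ cancels in the formula for $x_j$. It follows that the inverse map is holomorphic on $\{Q\ne0\}\subset B\times\CC$ and takes it into $\CC^m\times B$. The preimage of the origin lies in $\{f=t=0\}$, which has codimension two. Therefore $\rho$ is holomorphic on $\{Q\ne0\}$. As $\cO_B[z]$ is factorial, $\rho\in\cO_B[z][1/Q]$.
\end{proof}

\subsection{Residues}

\begin{proposition}\label{proposition:key}
Let $F$ be a prime divisor on a projective modification of $\cY$. Suppose that $F$ lies over $0\in\cX$, that $\ord_Ft=1$, and that $F$ has discrepancy $-1$ for $(\cY,Y_0)$. Put $s=\ord_Ff$ and $u=f/t^s$. If $u$ and $z$ restrict to rational functions on $F$ with $du\wedge dz\ne0$, then the map $F\to\cY$ factors through $z\colon F\dashrightarrow\PP^1$.
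\end{proposition}

\begin{proof}
Choose $k$ such that $kK_{\cY}$ is Cartier and $g$-very ample. Let $\sigma_i=\rho_i\,(df\wedge dz\wedge dt)^{\otimes k}$ be the generators of Lemma~\ref{lemma:forms}. They embed $g^{-1}(0)$ in a projective space. The functions $(u,z,t)$ are coordinates at a general point of $F$, and
\[
\frac{\sigma_i}{t^k}=\rho_it^{sk}\Bigl(du\wedge dz\wedge\frac{dt}{t}\Bigr)^{\otimes k}.
\]
These forms generate $\cO_{\cY}(k(K_{\cY}+Y_0))$. Since $F$ has discrepancy $-1$, the restrictions $R_i=(\rho_it^{sk})|_F$ are defined and not all zero. They are homogeneous coordinates of the map $F\to g^{-1}(0)$.

\medskip
\textit{Step 1. The position of the poles.}
Give $f,t,z$ the weights $s,1,0$. For $0\ne P\in\cO_B[z]$, write its part of lowest weight as $t^w\overline P(u,z)$ with $\overline P\in\CC[u,z]$. Since $u$ and $z$ are algebraically independent on $F$, we have $\ord_FP=w$ and $(P/t^w)|_F=\overline P$.

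If $P$ is an ordinary factor of $Q$, then $\overline P\in\CC[z]$. By Lemma~\ref{lemma:special}, all the special factors give the same polynomial
\[
\ell=\overline{p_1z-\gamma p_2}.
\]
We put $\ell=1$ if there is no special index. The monomial $fz$ occurs in $p_1z-\gamma p_2$ and has weight $s$, whereas any monomial divisible by $f^2$ has weight at least $2s$. So $\ell$ has degree at most one in $u$, and
\[
R_i\in\CC(z)[u,1/\ell].
\]

\textit{Step 2. The order of the poles.}
Take a resolution $\cV\to\cY$ which is an isomorphism outside $Y_0$, on which $F$ appears, and on which the reduced preimage $T$ of $Y_0$ has simple normal crossings. As $(\cY,Y_0)$ is log canonical, $\sigma_i/t^k$ is a section of $k(K_{\cV}+T)$. Its residue $R_i\,(du\wedge dz)^{\otimes k}$ is then a section of $k(K_F+(T-F)|_F)$. Such a logarithmic form has order at least $-k$ along every divisor over $F$.

Now use the generically finite map $(u,z)\colon F\dashrightarrow\PP^1\times\PP^1$. Every curve $G\subset\PP^1\times\PP^1$ is dominated by a divisor $G'$ over $F$. For a $k$-canonical form, $\ord_{G'}+k$ equals $\ord_G+k$ times the ramification index. Hence $R_i\,(du\wedge dz)^{\otimes k}$ has order at least $-k$ along every such $G$.

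\medskip
\textit{Step 3. Conclusion.}
Regard $R_i\,(du)^{\otimes k}$ as a $k$-canonical form on the projective line over $\CC(z)$. Its poles have order at most $k$, and they lie at $u=\infty$ and at the zero of $\ell$. If $R_i\ne0$, its divisor has degree $-2k$. So $\ell$ has degree one, both poles have order exactly $k$, and there are no zeros. Thus $R_i\ell^k\in\CC(z)$ for all $i$, and the ratios of the $R_i$ are functions of $z$.
\end{proof}

\section{Stable models are small}
\label{section:small}

Lemma~\ref{lemma:node} allows us to include forks along with big nodes.

\begin{theorem}\label{theorem:small}
Let $X$ be a rational surface singularity with reduced fundamental cycle, each of whose nodes is big or a fork. Then a stable model of a smoothing of $X$ has no exceptional divisor.
\end{theorem}

\begin{proof}
Suppose that there is one, and take $f$, $E$, $\Delta$ as in Lemma~\ref{lemma:good-curve}. By Lemma~\ref{lemma:node}, the curve $\Delta$ corresponds to a big node $v$. Define $p_1$ and $z$ as in Section~\ref{section:forms}, and work in the coordinates \eqref{equation:local}. By \eqref{equation:nonconstant}, the restriction of $z|_Y$ to $\Delta$ is a non-constant function $z_0(\zeta)$. Write
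\[
z=z_0(\zeta)+\frac{A}{p_1},\qquad A=x_1-a_{12}-z_0(\zeta)p_1 .
\]
Then $A$ is a holomorphic germ on $\cY$, and $A|_Y$ vanishes to order at least two along $\Delta$. The function $z$ need not be holomorphic on $\cY$ along $\Delta$. We therefore look for the first divisor between $Y$ and $E$ on which it differs from $z_0(\zeta)$.

\medskip
\textit{Step 1. The choice of a divisor.}
Expand germs as in \eqref{equation:expansion}, with $\xi=f$. For $0<s\le n$, let $\nu_s$ be the least value of $si+j$ that occurs. For a fixed nonzero germ, Dickson's lemma shows that $\nu_s$ is the minimum of finitely many linear functions of $s$ with integer coefficients. Put
\[
\delta(s)=\nu_s(A)-\nu_s(p_1),
\]
with $\delta=\infty$ if $A=0$. A term of $A$ with $j=0$ has $i\ge2$, and a term with $j\ge1$ has $si+j\ge1-s/n$. Also $\nu_s(p_1)\le s$. So $\delta(s)>0$ for small $s$.

From now on, let $s$ be the smallest zero of $\delta$ in $(0,n]$, and let $s=n$ if there is no zero. This number is rational. A base change preserves our assumptions and multiplies $n$ and $s$ by its degree. So we may assume that $s$ is an integer.

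If $s=n$, let $F=E$. If $s<n$, let $F$ be the $s$-th exceptional divisor obtained by resolving the transversal $A_{n-1}$-singularity of $\cY$ along $\Delta$. In both cases $F$ is given by $t=0$ in a chart with coordinates $(u,\zeta,t)$, where
\[
f=t^su,\qquad \eta=t^{n-s}/u ,
\]
and $\ord_F=\nu_s$. The sheaf $\cO_{\cY}(K_{\cY}+Y_0)$ is locally generated by
\[
\frac{df}{f}\wedge d\zeta\wedge\frac{dt}{t}=\frac{du}{u}\wedge d\zeta\wedge\frac{dt}{t}.
\]
Hence $F$ has discrepancy $-1$.

\medskip
\textit{Step 2. The restriction of $z$ to $F$.}
Since $\delta(s)\ge0$, we have
\[
z|_F=z_0(\zeta)+w(u,\zeta),\qquad w=(A/p_1)|_F .
\]
If $\delta(s)>0$, then $w=0$. Suppose that $\delta(s)=0$. Then $w\ne0$ is the quotient of the parts of lowest weight of $A$ and $p_1$. The left derivative of $\nu_s$ with respect to $s$ is the highest power of $u$ in such a part. The left derivative of $\delta$ at its first zero is negative. So the numerator of $w$ has smaller degree in $u$ than the denominator.

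In either case $w$ is holomorphic in $(1/u,\zeta)$ near $1/u=0$ and vanishes on $1/u=0$. As $z_0$ is non-constant, $du\wedge dz\ne0$ on $F$. By Proposition~\ref{proposition:key}, the map $F\to\cY$ factors through $z$.

\medskip
\textit{Step 3. The contradiction.}
If $s=n$, this is impossible, since the image of $F$ is the surface $E$. If $s<n$, then $F$ maps onto $\Delta$ by $\zeta$, so $d\zeta\wedge dz=0$ on $F$. Thus $w$ does not depend on $u$, and hence $w=0$. But $s<n$ means that $\delta(s)=0$, so $w\ne0$.
\end{proof}

\begin{theorem}\label{theorem:main}
Let $X$ be as in Theorem~\ref{theorem:small}, and let $\cX$ be any smoothing of $X$. Then $\cR(\cX)$ is finitely generated. The threefold $\cU=\Proj\cR(\cX)$ has canonical singularities, and its central fiber $U$ is irreducible and semi-log canonical.
\end{theorem}

\begin{proof}
Let $\cX'\to\cX$ be a base change which has a stable model $g\colon\cY\to\cX'$. By Theorem~\ref{theorem:small}, $g$ is small. Hence $\cR(\cX')=\bigoplus_k g_*\cO_{\cY}(kK_{\cY})$. This algebra is finitely generated, and its $\Proj$ is $\cY$.

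The map $\cX'\to\cX$ is finite and flat. Outside the origin $t$ is a smooth map, so the relative canonical sheaves correspond there. Direct image from the complement of the origin commutes with flat base change. Therefore
\[
\cR(\cX')\cong\cR(\cX)\otimes_{\cO_{\cX}}\cO_{\cX'} .
\]
By faithful flatness, $\cR(\cX)$ is finitely generated, and $\cY$ is the base change of $\cU$. In particular $U\cong Y_0$, which is irreducible and semi-log canonical.

By \cite[Lemma~6.2]{KM}, $\cU$ is normal and small over $\cX$, and $K_{\cU}$ is $\QQ$-Cartier and relatively ample. The divisor $K_{\cU}+U$ pulls back to $K_{\cY}+Y_0$, so $(\cU,U)$ is log canonical. Thus $\cU$ is itself a stable model, and it has canonical singularities.
\end{proof}

\begin{remark}
Koll\'ar's definition of a $P$-modification also requires the first direct image of $\cO_U$ on $X$ to vanish. This holds here. Indeed $\cX$ has rational singularities by Elkik~\cite{Elkik}, and so does $\cU$. Hence the higher direct images of $\cO_{\cU}$ vanish, and one applies the sequence $0\to\cO_{\cU}\xrightarrow{\,t\,}\cO_{\cU}\to\cO_U\to0$.
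\end{remark}

\section{Nodes of excess two}
\label{section:sharp}

\subsection{Smoothings of negative weight}

We obtain smoothings from a rational surface containing a star-shaped curve that supports an ample divisor. The construction is due to Pinkham~\cite[Theorem~6.7]{Pinkham-1978}; see also H.~Park--J.~Park--Shin--Urz\'ua~\cite[Section~11]{PPSU}. We give the form that we need.

Let $\widetilde Z$ be a smooth projective rational surface, and let $\widetilde C\subset\widetilde Z$ be a smooth rational curve with $\widetilde C^2=2$. Suppose that $r\ge3$ disjoint chains of smooth rational curves, of self-intersections at most $-2$, form a star-shaped normal crossing divisor with center $\widetilde C$. The $i$-th chain meets $\widetilde C$ at a point $P_i$. Let $\alpha_i/\beta_i$ be its Hirzebruch--Jung continued fraction, read from $\widetilde C$. Let $\pi\colon\widetilde Z\to Z$ contract the chains, and put $C=\pi(\widetilde C)$.

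\begin{proposition}\label{proposition:cone}
Assume that $C$ is ample. Let $R=\bigoplus_{j\ge0}H^0(Z,jC)$, and let $t\in R_1$ be the section defining $C$.
\begin{enumerate}
\item The cone $\cX=\Spec R$ is a smoothing of a weighted homogeneous rational singularity. Its central curve has self-intersection $-(r+2)$, and its arms have continued fractions $\alpha_i/(\alpha_i-\beta_i)$.
\item If the canonical algebra of the germ of $\cX$ at the vertex is finitely generated, then so is the section ring of $K_Z+cC$ for every $c\in\QQ$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Put $D=\pi^*C|_{\widetilde C}=\widetilde C|_{\widetilde C}+\sum(\beta_i/\alpha_i)P_i$. The pair $(Z,C)$ is toric near each singular point, and comparing monomials gives exact sequences
\[
0\to\cO_Z((j-1)C)\to\cO_Z(jC)\to\cO_{\widetilde C}(\lfloor jD\rfloor)\to0 .
\]
We have $H^1(\cO_Z)=0$, and $\deg\lfloor jD\rfloor\ge0$ for $j\ge0$. So $H^1(Z,jC)=0$ for $j\ge0$ by induction, and $R/tR=\bigoplus_j H^0(\widetilde C,\lfloor jD\rfloor)$. By Pinkham~\cite{Pinkham-1977}, this ring defines a normal singularity with central weight $-\deg\lceil D\rceil=-(r+2)$ and with the stated arms. Its fundamental cycle is reduced and has arithmetic genus zero, so it is rational. The fibers over $t\ne0$ are isomorphic to the smooth surface $Z\setminus C$.

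(2) Outside a subset of codimension two, $\cX$ is a principal $\CC^*$-bundle over the smooth locus of $Z$. Hence
\[
M_k:=H^0(\cX,kK_{\cX})=\bigoplus_{j\in\mathbb Z}H^0(Z,kK_Z+jC).
\]
The quotient $M_k/\sum_{0<i<k}M_iM_{k-i}$ is a finite graded $R$-module, so it vanishes if its analytic stalk at the vertex does. Under our assumption, $\bigoplus_kM_k$ is therefore a finitely generated bigraded $\CC$-algebra. The section ring of $K_Z+cC$ is its subring in the degrees $j=ck$. This is the ring of invariants of a subtorus of $(\CC^*)^2$, and so it is finitely generated.
\end{proof}

\subsection{Blowing up a grid}

Fix $r\ge9$ and put $b=r-4$. In $\PP^1\times\PP^1$ consider the $r$ lines
\[
V_i=\{x=i\}\quad(1\le i\le4),\qquad H_j=\{y=y_j\}\quad(1\le j\le b),
\]
where
\begin{equation}\label{equation:positions}
y_1=1,\qquad y_2=-1,\qquad y_3=2,\qquad y_j=j\sqrt{-1}\quad(j\ge4).
\end{equation}
Choose a smooth curve $\widetilde C$ of bidegree $(1,1)$ which contains none of the grid points $V_i\cap H_j$. Strict transforms will keep their names.

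Blow up all $4b$ grid points. Then consider the five ordered pairs
\begin{equation}\label{equation:pairs}
(V_1,H_1),\quad(H_1,V_2),\quad(V_2,H_2),\quad(H_2,V_1),\quad(H_3,V_1).
\end{equation}
For each such pair $(A,A')$, let $T$ be the exceptional curve over $A\cap A'$. Blow up $T\cap A'$, and call the new exceptional curve $G$. Let $\widetilde Z$ be the resulting surface. The lines and the five $(-2)$-curves $T$ form $r$ disjoint chains attached to $\widetilde C$. Their continued fractions are listed below, where $2^k$ stands for $k$ entries equal to $2$.
\[
\begin{array}{c|c|c}
\text{first curve}&\alpha/\beta&\alpha/(\alpha-\beta)\\ \hline
V_1&[b+2,2]&[2^{b},3]\\
V_2&[b+1,2]&[2^{b-1},3]\\
V_3,\ V_4&[b]&[2^{b-1}]\\
H_1,\ H_2&[5,2]&[2^3,3]\\
H_3&[4,2]&[2^2,3]\\
H_4,\dots,H_b&[4]&[2^3]
\end{array}
\]
Let $\pi\colon\widetilde Z\to Z$ and $C$ be as in the previous subsection.

\begin{lemma}\label{lemma:canonical}
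The divisor $C$ is ample, and $K_Z\sim_{\QQ}\lambda C+\sum_Gn_GG$ for some rational numbers $\lambda$ and $n_G>0$.
\end{lemma}

\begin{proof}
We have $C^2\ge2$. A curve in $\widetilde Z$ which misses $\widetilde C$ is exceptional over $\PP^1\times\PP^1$, and every such curve belongs to a chain or meets one. So $C$ meets every curve of $Z$, and it is ample by the Nakai--Moishezon criterion.

Put $\theta=\frac br\sum V_i+\frac4r\sum H_j$ and $\lambda=\frac{4b}{r}-2$. Then $K_{\PP^1\times\PP^1}+\theta\sim_{\QQ}\lambda\widetilde C$. The divisor $\theta$ has multiplicity one at each grid point. At a point $T\cap A'$, the multiplicity of its strict transform is the coefficient $\theta_{A'}<1$ of $A'$. Hence
\[
K_{\widetilde Z}+\theta\sim_{\QQ}\lambda\widetilde C+\sum_G(1-\theta_{A'})G .
\]
Pushing forward to $Z$ gives the formula.
\end{proof}

Let $S$ be the blow-up of $\PP^1\times\PP^1$ at the grid points other than the five in \eqref{equation:pairs}. Write $e_{ij}$ for the exceptional curve over $V_i\cap H_j$. There is a birational morphism $\widetilde Z\to S$.

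\begin{lemma}\label{lemma:nef}
There are rational numbers $w_A>0$, one for each line $A$, such that the divisor $M=\widetilde C+\sum w_AA$ on $S$ has degree zero on every line. It is nef and big, but it is not semiample.
\end{lemma}

\begin{proof}
On $S$, two lines meet only if they form a pair in \eqref{equation:pairs}. The lines that occur in no pair have negative self-intersection, and
\[
V_1^2=3-b,\qquad V_2^2=2-b,\qquad H_1^2=H_2^2=-2,\qquad H_3^2=-3 .
\]
Project $V_1$ and $V_2$ to the orthogonal complement of $H_1,H_2,H_3$. The intersection matrix of the projections is
\[
\begin{pmatrix}\frac{13}{3}-b&1\\1&3-b\end{pmatrix},
\]
which is negative definite for $b\ge5$. So the lines form a negative definite configuration. As $\widetilde C\cdot A=1$ for each line, the $w_A$ exist, are unique, and are positive. The effective divisor $M$ has non-negative degree on its own components, and $M^2=M\cdot\widetilde C>0$. Hence $M$ is nef and big.

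For each blown-up point put $m_{ij}=M\cdot e_{ij}=w_{V_i}+w_{H_j}>0$. By symmetry $w_{H_1}=w_{H_2}$, so $m_{i1}=m_{i2}$ for $i=3,4$.

Suppose that $|kM|$ is base point free, where $k>0$ and $kM$ is integral. A general member is disjoint from all the lines. Let $\Phi(x,y)=0$ be its image in $\PP^1\times\PP^1$. This curve meets each line only at the blown-up points, with intersection multiplicities $km_{ij}$. Therefore
\[
\Phi(i,y)=c_i\prod_j(y-y_j)^{km_{ij}},\qquad
\Phi(x,y_j)=c_j'\prod_i(x-i)^{km_{ij}},
\]
where the constants are nonzero and the products run over the blown-up points of the line. The second formula shows that $\Phi(x,y_1)/\Phi(x,y_2)$ does not depend on $x$. But the first formula and \eqref{equation:positions} give
\[
\left|\frac{\Phi(1,y_1)}{\Phi(1,y_2)}\right|=1,\qquad
\left|\frac{\Phi(2,y_1)}{\Phi(2,y_2)}\right|=3^{-km_{23}},
\]
because the products run over $j\ge4$ for $V_1$ and over $j\ge3$ for $V_2$. This is a contradiction.
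\end{proof}

\begin{theorem}\label{theorem:sharp}
For $r\ge9$, the cone $\cX$ over $(Z,C)$ is a smoothing of a weighted homogeneous rational singularity with central curve of self-intersection $-(r+2)$ and with the $r$ arms in the last column of the table. Its canonical algebra is not finitely generated.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition~\ref{proposition:cone}(1) and Lemma~\ref{lemma:canonical}.

Let $\widetilde M$ be the pull-back of $M$ to $\widetilde Z$. Let $\Sigma$ be the union of the chains and the five curves $G$. Then $\widetilde M$ has degree zero on each component of $\Sigma$, and $\widetilde M-\widetilde C$ is supported on $\Sigma$. Hence
\[
\widetilde M=\pi^*\Bigl(C+\sum_Gm_GG\Bigr)
\]
for some $m_G\in\QQ$. Choose a rational $\varepsilon>0$ with $\varepsilon m_G\le n_G$ for all $G$, and put $L=K_Z+(\varepsilon-\lambda)C$. By Lemma~\ref{lemma:canonical},
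\[
\pi^*L\sim_{\QQ}\varepsilon\widetilde M+\pi^*\sum_G(n_G-\varepsilon m_G)G .
\]
The last term is effective and supported on $\Sigma$, which is negative definite by the Hodge index theorem. So this is the Zariski decomposition of $\pi^*L$. It follows that $H^0(Z,kL)=H^0(S,k\varepsilon M)$ for all sufficiently divisible $k$; see \cite[Proposition~2.3.21]{Lazarsfeld}.

If $\cR(\cX)$ were finitely generated, then the section ring of a multiple of $M$ would be finitely generated by Proposition~\ref{proposition:cone}(2). A nef and big divisor with finitely generated section ring is semiample \cite[Theorem~2.3.15]{Lazarsfeld}. This contradicts Lemma~\ref{lemma:nef}.
\end{proof}

\begin{example}
For $r=9$ the central curve has self-intersection $-11$, and the arms are
\[
[2^5,3],\ [2^4,3],\ [2^3,3],\ [2^3,3],\ [2^2,3],\ [2^4],\ [2^4],\ [2^3],\ [2^3].
\]
If $-11$ is replaced by any smaller integer, then Theorem~\ref{theorem:main} applies to every singularity with the resulting graph.
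\end{example}

\begin{remark}
The bound is sharp as a bound that is uniform in the valency. We do not know whether excess two suffices for nodes of valency at most eight.
\end{remark}

\end{document}
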